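\documentclass[oneside,leqno,10pt]{amsart}
\usepackage{amssymb,fullpage,hyperref}
\usepackage[british]{babel}
\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Hy}{\mathbb{H}^3}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Rep}{\mathtt{Rep}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\tr}{tr}
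\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Vol}{Vol}

\title{Group Algebras of Hyperbolic 3-Manifolds and the Isomorphism Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that a group whose complex group algebra is isomorphic, or just Morita
equivalent, to that of the fundamental group of a closed orientable hyperbolic
3-manifold is itself the fundamental group of such a manifold. The two manifolds
have the same volume, the same traces and the same Laplace spectrum. This solves
the isomorphism problem for these groups up to finite ambiguity, and completely
for every manifold which is determined by its spectrum, such as the Weeks
manifold. No information about the units of the group algebra is used. We find
the holonomy inside the category of representations by means of algebraic
K-theory and volume rigidity.
\end{abstract}
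\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

In \cite{higman} Higman proved that the only units in the group algebra of a
locally indicable group $\Gamma$ are the scalar multiples of group elements. It
follows that $\Gamma$ can be read off from its group algebra: if
$\C\Lambda\simeq\C\Gamma$ for some other group $\Lambda$, then
$\Lambda\simeq\Gamma$. The \emph{isomorphism problem} asks which groups are
determined by their group rings in this way.

Not all of them are. The two groups of order four have the same complex group
algebra, and there are even non-isomorphic finite groups with the same integral
group ring \cite{hertweck}. Nor does Higman's argument extend to all torsion-free
groups, since Gardam has found non-trivial units for the fundamental group of a
closed flat 3-manifold \cite{gardam}.

Consider now a hyperbolic 3-manifold of finite volume. If its first Betti number
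is positive, as it is for cusped and for non-orientable manifolds, then its group
is locally indicable \cite{brw} and Higman's theorem applies. This leaves the
rational homology spheres. Here the units are known to be trivial when the group
is left-orderable or, more generally, diffuse, which includes the manifolds of
large injectivity radius \cite{delzant,bowditch}. These criteria already fail for
the Weeks manifold, the closed orientable one of least volume \cite{cd,kr}.
Without control of the units it was not known, as far as we are aware, that
$\Lambda$ has to be a 3-manifold group, or that there are only finitely many
possibilities for it. We prove both, and we need only the abelian category
$\Rep(\Gamma)$ of $\C\Gamma$-modules, without its tensor product.

\begin{thm*}[\ref{main}, \ref{spectra}]
Let $M$ be a closed orientable hyperbolic 3-manifold with fundamental group
$\Gamma$, and let $\Lambda$ be an arbitrary group. If
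$\Rep(\Gamma)\simeq\Rep(\Lambda)$ as $\C$-linear categories, then $\Lambda$ is
the fundamental group of a closed orientable hyperbolic 3-manifold $N$. The
manifolds $M$ and $N$ have the same volume, the same length spectrum with
multiplicities and the same Laplace spectrum, and suitable lifts of $\Gamma$ and
$\Lambda$ to $\SL_2(\C)$ have the same set of traces.
\end{thm*}

The hypothesis is satisfied if $R\Lambda\simeq R\Gamma$ as $R$-algebras for some
subring $R\subset\C$, for instance $R=\Z$.

As we cannot locate $\Lambda$ among the units of $\C\Gamma$, we look for it
inside $\SL_2(\C)$. Let $V$ be the two-dimensional representation of $\Gamma$
given by a lift of the holonomy. An equivalence sends $V$ to a two-dimensional
representation $E$ of $\Lambda$, and our task is to show that $E$ is faithful and
discrete. Neither property is visibly categorical.

Every representation of $\Gamma$ has a \emph{volume}, which is a value of the
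Borel regulator. Using the Farrell--Jones isomorphism for $K_3(\C\Gamma)$ we show
that equivalences preserve volumes. In each dimension the volume is maximised
only by a symmetric power of $V$, up to a twist by a character. So, although the
equivalence knows nothing about tensor products, it is forced to send
$\Sym^k V$ to $\Sym^k E$, once the twists have been removed. The characters of
these representations are exponential polynomials in $k$, and from them we read
off the eigenvalues of the individual elements of $\Lambda$.

\begin{cor*}[\ref{finite}]
Up to isomorphism, only finitely many groups have a complex group algebra Morita
equivalent to $\C\Gamma$. If $M$ is determined by its Laplace spectrum, in
particular if it is determined by its volume, then $\Gamma$ is the only one.
\end{cor*}

This falls short of a complete solution of the isomorphism problem for these
groups. There exist isospectral hyperbolic 3-manifolds which are not isometric
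\cite{vigneras,reid}, and we do not know whether their group algebras always
tell them apart. Over $\Z$ we can remove the ambiguity for a class of congruence
subgroups (Corollary \ref{congruence}).

The closest statements we know of concern profinite completions. Liu \cite{liu}
proved that these determine a hyperbolic 3-manifold group up to finitely many
possibilities among 3-manifold groups. Bridson, McReynolds, Reid and Spitler
\cite{bmrs} proved that the Weeks group is profinitely rigid among all finitely
generated residually finite groups, and the plan of recognising an unknown group
through a two-dimensional representation is taken from their work. That
hyperbolic volume is a regulator is well known \cite{goncharov,ny}. The deep
results we rely on are the Farrell--Jones isomorphism of Bartels and Reich
\cite{br}, the volume rigidity theorem of Bucher, Burger and Iozzi \cite{bbi}
and, for the spectra only, a formula of M\"uller \cite{mueller}.

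\subsubsection*{Structure of the Paper}
The first section collects the elementary properties of equivalences, and the
second shows that they preserve volumes. In the third section we prove that
$\Lambda$ is a lattice, and in the fourth we compare spectra. The last section
contains two arithmetic consequences.

\subsubsection*{Conventions}
Throughout, $M$ is a closed oriented hyperbolic 3-manifold and $\Gamma=\pi_1M$.
Representations are complex left modules, and $\one$ is the trivial one. A
finite-dimensional representation is \emph{unimodular} if its determinant is
trivial.

We fix a lift $V$ of the holonomy to $\SL_2(\C)$ \cite{culler} and put
$V_k=\Sym^kV$. In a suitable basis the entries of $V$ are algebraic numbers
\cite[Chapter 3]{mr}. For $\gamma\neq1$ we write $\mu_\gamma$ for the eigenvalue
of $\gamma$ on $V$ with $|\mu_\gamma|>1$, and we set $\mu_1=1$. The closed
geodesic in the class of $\gamma$ has length $2\log|\mu_\gamma|$.

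An \emph{exponential polynomial} is a sequence $k\mapsto\sum_ip_i(k)\alpha_i^k$,
where the sum is finite, the $p_i$ are non-zero polynomials and the \emph{bases}
$\alpha_i\in\C^\times$ are distinct. The $p_i$ and $\alpha_i$ are determined by
the values of the sequence for large $k$.

\section{Equivalences}

Let $\Lambda$ be any group and let $F\colon\Rep(\Gamma)\to\Rep(\Lambda)$ be a
$\C$-linear equivalence, with inverse $G$.

\subsection{Traces}
By Morita's theorem $F\simeq P\otimes_{\C\Gamma}(-)$, where $P$ is a
$(\C\Lambda,\C\Gamma)$-bimodule which is a finitely generated projective
generator on either side. Write $P=e(\C\Gamma)^m$ for an idempotent matrix $e$.
An element $\lambda\in\Lambda$ acts on $P$ by a matrix
$u(\lambda)\in eM_m(\C\Gamma)e$, and it acts on $FW=eW^m$ by the same matrix.
Summing the diagonal entries of $u(\lambda)$ gives the following.

\begin{lem}\label{traces}
The functor $F$ preserves finite-dimensionality. For each $\lambda\in\Lambda$
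there are complex numbers $a_\gamma(\lambda)$, almost all zero, such that
\[
\tr(\lambda\,|\,FW)=\sum_{\gamma\in\Gamma}a_\gamma(\lambda)\tr(\gamma\,|\,W)
\]
for every finite-dimensional $W$. The same holds for $G$, with the roles of the
two groups exchanged.
\end{lem}

\subsection{Assembly}
Write $\mathbf K(\C)$ for the algebraic K-theory spectrum of the field $\C$. As
$\Gamma$ is torsion-free and $\C$ is a regular ring, the Farrell--Jones
isomorphism takes the following form.

\begin{thm}[\cite{br}, see also \cite{blr}]\label{fj}
The assembly map $H_n(M;\mathbf K(\C))\to K_n(\C\Gamma)$ is an isomorphism for
all $n$.
\end{thm}

In particular $K_0(\C\Gamma)=\Z$ and
$K_1(\C\Gamma)=\C^\times\times H_1(\Gamma;\Z)$. If an automorphism $w$ of a
finitely generated projective right $\C\Gamma$-module $Q$ has class
$(s,\gamma)$ in $K_1$, then
\begin{equation}\label{det}
\det(w\,|\,Q\otimes_{\C\Gamma}W)=s^{\dim W}\det(\gamma\,|\,W)
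\end{equation}
for every finite-dimensional $W$. We assume no analogue of Theorem \ref{fj} for
$\Lambda$.

Let us call $F$ \emph{normalised} if $F\one\simeq\one$.

\begin{lem}\label{normal}
The functors $F$ and $G$ preserve dimensions, and $F$ becomes normalised after
composing it with the twist by a character of $\Gamma$. The group $\Lambda$ is
finitely generated. If $F$ is normalised, then a finite-dimensional $W$ is
unimodular if and only if $FW$ is.
\end{lem}

\begin{proof}
If $P$ has class $r\in\Z=K_0(\C\Gamma)$ then $\dim FW=r\dim W$ for
finite-dimensional $W$. Taking $W=G\one$ shows that $r=1$. Thus $G\one$ is a
character $\eta$, and $F(\eta\otimes-)$ is normalised.

Assume now that $F$ is normalised. The $\C\Gamma$-module $\one$ is finitely
presented, hence so is the $\C\Lambda$-module $\one$. The augmentation ideal of
$\C\Lambda$ is therefore finitely generated, and so is $\Lambda$.

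Let $(s(\lambda),h(\lambda))\in K_1(\C\Gamma)$ be the class of the action of
$\lambda$ on $P$. Applying \eqref{det} to $\one$ gives $s(\lambda)=1$. Applying
it to $W$ and to $\det W$ then gives $\det(FW)\simeq F(\det W)$, and the right
hand side is trivial exactly when $\det W$ is.
\end{proof}

From now on $F$ is assumed to be normalised.

\section{Volumes}

\subsection{The Borel Class}
We recall what we need from \cite{bbi}. For $n\geq2$ the continuous cohomology
$H^3_c(\GL_n(\C);\R)$ is spanned by the \emph{Borel class} $\beta_n$, which is
pulled back from $\PSL_n(\C)$. It is normalised so that $\beta_2$ is the class of
the volume form of $\Hy$ and $\beta_{n+1}$ restricts to $\beta_n$. We put
$\beta_1=0$. Since $H^2_c(\GL_n(\C);\R)=0$, the K\"unneth formula shows that
these classes are \emph{additive}: the restriction of $\beta_{m+n}$ to
$\GL_m\times\GL_n$ is the sum of the pullbacks of $\beta_m$ and $\beta_n$.

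Given a group $\Delta$, a class $z\in H_3(\Delta;\Q)$ and an $n$-dimensional
representation $W$, let $\vol_z(W)$ be the value on $z$ of the pullback of
$\beta_n$. For every two-dimensional representation $E$ one has
\begin{equation}\label{sym}
\vol_z(\Sym^kE)=\binom{k+2}{3}\vol_z(E).
\end{equation}
For $\Delta=\Gamma$ and $z=[M]$ we simply write $\vol(W)$. Thus $\vol(V)=\Vol M$,
while the complex conjugate of $V$ has volume $-\Vol M$.

\begin{thm}[\cite{bbi}]\label{rigidity}
Let $W$ be a representation of $\Gamma$ of dimension $k+1\geq2$. Then
$|\vol(W)|\leq\binom{k+2}{3}\Vol M$. Equality holds if and only if the
homomorphism $\Gamma\to\PSL_{k+1}(\C)$ defined by $W$ is conjugate to the one
defined by $V_k$ or by its complex conjugate.
\end{thm}

Taking the sign into account, if $\vol(W)=\binom{k+2}{3}\Vol M$ then
$W\simeq V_k\otimes\chi$ for a character $\chi$.

\subsection{Two Functionals}
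Put $A=\C\Gamma$. Block sum makes $H_*(\GL(A);\Q)$ a commutative and
cocommutative graded Hopf algebra. By the Milnor--Moore theorem, for $n\geq1$ the
Hurewicz map identifies $K_n(A)_\Q$ with its space of indecomposables in degree
$n$. So a sequence of classes in $H^3(\GL_m(A);\C)$, $m\geq1$, which is additive
in the above sense defines a linear functional on $K_3(A)_\Q$.

If a group $\Delta$ acts on a finitely generated projective right $A$-module $Q$,
then adding a complement with trivial action gives a homomorphism
$\Delta\to\GL(A)$. Passing to indecomposables, we obtain maps
\[
\kappa_Q\colon H_n(\Delta;\Q)\longrightarrow K_n(A)_\Q .
\]
Equivalently, $\kappa_Q$ is the rationalisation of the map
$\pi_n^s(B\Delta)\to K_n(A)$ induced by the map from $B\Delta$ to the infinite
loop space $B\GL(A)^+$. We write $\kappa$ for the case of $\Gamma$ acting on $A$.

Our first functional depends on a finite-dimensional $A$-module $W$. The group
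$\GL_m(A)$ acts on $W^m$, and the pullbacks of the Borel classes are additive.
They define a functional $b_W$ with
\begin{equation}\label{bW}
b_W(\kappa_Qz)=\vol_z(Q\otimes_AW).
\end{equation}
It is the composition of the map $W_*\colon K_3(A)\to K_3(\C)$ induced by
$(-)\otimes_AW$ with the Borel regulator $b\colon K_3(\C)\to\R$.

The second one is a component of the Dennis trace. Let
$\xi\in H^3(\Gamma;\C)=\Ext^3_A(\one,\one)$ be the class with
$\langle\xi,[M]\rangle=1$. The exact functor $W\mapsto W^m$, from $A$-modules to
representations of $\GL_m(A)$, sends $\xi$ to an element of
\[
\Ext^3_{\GL_m(A)}(\C^m,\C^m)=H^3(\GL_m(A);\End\C^m).
\]
The traces of these elements are additive, because over
$\GL_m(A)\times\GL_n(A)$ the functor splits as a direct sum. They define a
functional $\varepsilon$ with
\begin{equation}\label{eps}
\varepsilon(\kappa_Qz)=\langle\tr(Q\otimes_A\xi),z\rangle .
\end{equation}
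In particular $\varepsilon(\kappa[M])=1$.

\begin{lem}\label{functionals}
For every $y\in K_3(A)_\Q$ the number $\varepsilon(y)$ is rational, and for every
finite-dimensional $W$
\[
b_W(y)=\varepsilon(y)\vol(W)+b_\one(y)\dim W .
\]
If $y$ is in the image of $K_3(A)$ then $\varepsilon(y)$ is an integer.
\end{lem}

\begin{proof}
Rationally, Theorem \ref{fj} says that the map
\[
\bigoplus_{i=0}^3H_i(\Gamma;\Q)\otimes K_{3-i}(\C)\longrightarrow K_3(A)_\Q,
\qquad x\otimes a\longmapsto\kappa(x)\cdot a
\]
is an isomorphism \cite{loday}. Here $\kappa$ sends the generator of $H_0$ to
$[A]\in K_0(A)$. The formula holds for $y=\kappa[M]$ by \eqref{bW}, so let
$y=\kappa(x)\cdot a$ with $x$ of degree $i\leq2$.

We claim that $\varepsilon(y)=0$. By linearity we may assume that $x$ comes from
a homomorphism $\Delta\to\Gamma$, where $\Delta$ is trivial, infinite cyclic or a
closed orientable surface group. Then $y$ comes from $K_3(\C\Delta)_\Q$. On this
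group $\varepsilon$ is given by the construction above applied to $\xi|_\Delta$,
which is zero because $H^3(\Delta;\C)=0$.

Next, $W_*$ is linear over $K_*(\C)$, so $b_W(y)=b(W_*\kappa(x)\cdot a)$. For
$i=0$ this is $b_\one(y)\dim W$. For $i=1,2$ it is zero for all $W$, since $b$
vanishes on $K_1(\C)\cdot K_2(\C)$. Indeed, by Matsumoto's theorem that subgroup
is spanned by the symbols $\{a_1,a_2,a_3\}$, each of which is up to sign the
class of a one-dimensional representation of $\Z^3$, and $\beta_1=0$. This proves
the formula.

We have also seen that $\varepsilon(y)$ is the coefficient of $\kappa[M]$ in $y$,
so it is rational. This coefficient is computed by a degree one map $M\to S^3$,
through the induced homomorphism
\[
H_3(M;\mathbf K(\C))\longrightarrow\widetilde H_3(S^3;\mathbf K(\C))=K_0(\C)=\Z .
\]
The last assertion now follows from the integral form of Theorem \ref{fj}.
\end{proof}

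\subsection{Equivalences Preserve Volumes}
Since $F$ is a normalised equivalence, it sends $\xi$ to a non-zero class
$F\xi\in\Ext^3_{\C\Lambda}(\one,\one)=H^3(\Lambda;\C)$.

\begin{prop}\label{volumes}
For every $z\in H_3(\Lambda;\Q)$ the number $\langle F\xi,z\rangle$ is rational,
and
\[
\vol_z(FW)=\langle F\xi,z\rangle\vol(W)
\]
for every finite-dimensional $W$. If $\Lambda$ is the fundamental group of a
closed oriented aspherical 3-manifold $N$, then $\langle F\xi,[N]\rangle$ is an
integer.
\end{prop}

\begin{proof}
The group $\Lambda$ acts on the projective right $A$-module $P$. Apply Lemma
\ref{functionals} to $y=\kappa_Pz$. By \eqref{bW} and \eqref{eps} we have
$b_W(y)=\vol_z(FW)$ and $\varepsilon(y)=\langle F\xi,z\rangle$, while
$b_\one(y)=\vol_z(\one)=0$.

A closed oriented 3-manifold $N$ is parallelisable, so $[N]$ lifts to
$\pi_3^s(N)$. Hence $\kappa_P[N]$ is in the image of $K_3(A)$.
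\end{proof}

\section{Lattices}

We come to the main argument. Put $E=FV$. By Lemma \ref{normal} this is a
two-dimensional unimodular representation, that is, a homomorphism
$\Lambda\to\SL_2(\C)$.

\begin{thm}\label{main}
The representation $E$ is a lift of the holonomy of a closed orientable
hyperbolic 3-manifold $N$ with fundamental group $\Lambda$. Moreover:
\begin{enumerate}
\item $FV_k\simeq\Sym^kE$ for all $k\geq0$;
\item $\{\tr(\lambda\,|\,E):\lambda\in\Lambda\}
      =\{\tr(\gamma\,|\,V):\gamma\in\Gamma\}$;
\item $\Vol N=\Vol M$.
\end{enumerate}
\end{thm}

The proof occupies the rest of the section. For $\lambda\in\Lambda$ let
$\nu_\lambda^{\pm1}$ be its eigenvalues on $E$, and put
\[
U_k(x)=x^k+x^{k-2}+\dots+x^{-k}.
\]
The traces of $\gamma$ on $V_k$ and of $\lambda$ on $\Sym^kE$ are
$U_k(\mu_\gamma)$ and $U_k(\nu_\lambda)$. We have
$U_k(x)=(x^{k+1}-x^{-k-1})/(x-x^{-1})$ for $x\neq\pm1$, and
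$U_k(\pm1)=(k+1)(\pm1)^k$. In all cases $U_k(x)$ is an exponential polynomial in
$k$ whose set of bases is $\{x,x^{-1}\}$. Note also that $U_k(\mu_\gamma)\neq0$
for all $\gamma$ and all $k\geq0$.

We shall need one standard fact about the eigenvalues of $\Gamma$.

\begin{lem}\label{generic}
Let $\Gamma_0\subset\Gamma$ be a subgroup of finite index and let $L\subset\C$ be
a finitely generated field. Every coset of $\Gamma_0$ contains an element
$\gamma$ with $\mu_\gamma\notin L$.
\end{lem}

\begin{proof}
Enlarge $L$ so that it contains the entries of $V$. These entries and the
$\mu_\gamma$ are algebraic, so we may replace $L$ by the number field
$L\cap\overline\Q$. It has infinitely many primes $\mathfrak p$ whose residue
field is a prime field $\F_p$, and for almost all of them $V$ has a reduction
$\Gamma\to\SL_2(\F_p)$.

By Dickson's classification, a proper subgroup of $\SL_2(\F_p)$, $p\geq5$, is
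metabelian or has exponent dividing $120$. It therefore satisfies the law
$[[x_1^{120},x_2^{120}],[x_3^{120},x_4^{120}]]=1$. The group $\Gamma_0$ contains
a non-abelian free group, so it violates this law, and so does its reduction
modulo almost all $\mathfrak p$. For such a $\mathfrak p$ the group $\Gamma_0$,
and hence each of its cosets, maps onto $\SL_2(\F_p)$. Choose $\gamma$ in the
given coset whose characteristic polynomial is irreducible modulo $\mathfrak p$.
Being monic and $\mathfrak p$-integral, this polynomial has no root in $L$.
\end{proof}

\smallskip
{\scshape Symmetric powers correspond up to a twist.}
As $F\xi\neq0$, by Proposition \ref{volumes} we can choose $z\in H_3(\Lambda;\Q)$
with $\langle F\xi,z\rangle=1$. Then $\vol_z(FW)=\vol(W)$ for all
finite-dimensional $W$. The representation $G(\Sym^kE)$ has dimension $k+1$, and
by \eqref{sym}
\[
\vol\bigl(G(\Sym^kE)\bigr)=\vol_z(\Sym^kE)=\binom{k+2}{3}\vol_z(E)
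=\binom{k+2}{3}\Vol M .
\]
Theorem \ref{rigidity} gives characters $\chi_k$ of $\Gamma$ such that
\[
G(\Sym^kE)\simeq V_k\otimes\chi_k .
\]
They are unique, since $U_k(\mu_\gamma)\neq0$. In particular $\chi_0=\chi_1=1$.
As $\Sym^kE$ is unimodular, Lemma \ref{normal} gives $\chi_k^{k+1}=1$.

\smallskip
{\scshape The twists are periodic.}
Fix $\gamma\in\Gamma$. By Lemma \ref{traces} for $G$ there are numbers
$a'_\lambda(\gamma)$, almost all zero, such that
\begin{equation}\label{key}
\chi_k(\gamma)\,U_k(\mu_\gamma)
=\sum_{\lambda\in\Lambda}a'_\lambda(\gamma)\,U_k(\nu_\lambda)
\qquad\text{for all }k\geq0.
\end{equation}
So the roots of unity $\chi_k(\gamma)$ all lie in one finitely generated field,
and they take only finitely many values. For each of these values $\omega$, the
set $\{k:\chi_k(\gamma)=\omega\}$ is the zero set of the exponential polynomial
$\omega\,U_k(\mu_\gamma)-\sum a'_\lambda(\gamma)U_k(\nu_\lambda)$. By the
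Skolem--Mahler--Lech theorem \cite{lech} it is the union of a finite set and of
finitely many full residue classes in $\Z_{\geq0}$. Take a common modulus for all
$\omega$. Each residue class meets one of these zero sets in infinitely many
points, and so is contained in it. Thus $\chi_k(\gamma)$ is a periodic function
of $k\geq0$.

As $\Gamma$ is finitely generated, the sequence $(\chi_k)_{k\geq0}$ itself has
some period $m$. Its terms have finite order, so they are all trivial on a normal
subgroup $\Gamma_0$ of finite index.

\smallskip
{\scshape The twists are trivial.}
Write
\[
\chi_k(\gamma)=\sum_{\zeta^m=1}f_\zeta(\gamma)\,\zeta^k .
\]
The functions $f_\zeta$ are constant on the cosets of $\Gamma_0$. Suppose that,
for some $\zeta\neq\pm1$, the function $f_\zeta$ is non-zero on a coset $C$. Let
$L$ be the field generated by $\zeta$ and the entries of $V$ and $E$. It is
finitely generated, because both $\Gamma$ and $\Lambda$ are.

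Let $\gamma\in C$ with $\gamma\neq1$. Since $|\mu_\gamma|>1$, the $2m$ numbers
$\zeta'\mu_\gamma^{\pm1}$ with $\zeta'^m=1$ are distinct, and so
$\zeta\mu_\gamma$ is a base of the left hand side of \eqref{key}. It is then a
base of the right hand side, which means that $\zeta\mu_\gamma=\nu_\lambda^{\pm1}$
for some $\lambda$. Hence both
\[
\mu_\gamma+\mu_\gamma^{-1}\qquad\text{and}\qquad
\zeta\mu_\gamma+\zeta^{-1}\mu_\gamma^{-1}
\]
belong to $L$. As $\zeta\neq\zeta^{-1}$, it follows that $\mu_\gamma\in L$. This
holds for all $\gamma\in C$, contradicting Lemma \ref{generic}.

So only $\zeta=\pm1$ can occur, and $\chi_{k+2}=\chi_k$. Since $\chi_0=\chi_1=1$,
all the $\chi_k$ are trivial. This proves (1).

\smallskip
{\scshape The traces agree.}
Comparing bases in \eqref{key} now shows that each $\mu_\gamma$ is equal to some
$\nu_\lambda^{\pm1}$. Conversely, Lemma \ref{traces} and (1) give
$U_k(\nu_\lambda)=\sum_\gamma a_\gamma(\lambda)U_k(\mu_\gamma)$, so each
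$\nu_\lambda$ is equal to some $\mu_\gamma^{\pm1}$. This proves (2).

\smallskip
{\scshape The representation $E$ is faithful.}
The matrix coefficients of the $V_k$ span the regular functions on $\SL_2$, and
these take arbitrary values on any finite set. So no non-zero element of
$\C\Gamma$ acts as zero on every $V_k$. If $\lambda$ acts trivially on $E$, then
by (1) it acts trivially on every $FV_k$. This means that the entries of
$u(\lambda)-e$ act as zero on every $V_k$, and so $u(\lambda)=e$. As $P$ is a
faithful $\C\Lambda$-module, $\lambda=1$.

\smallskip
{\scshape Its image is a cocompact lattice.}
The manifold $M$ has only finitely many closed geodesics of bounded length, so
the set of traces in (2) is closed and discrete in $\C$. The representation $E$
is irreducible because $V$ is. By Burnside's theorem there are
$\lambda_1,\dots,\lambda_4\in\Lambda$ which span $\End E$. Suppose that a
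sequence $x_n\in\Lambda$ converges to $1$ in $\SL_2(\C)$. Then
$\tr(x_n\lambda_j)=\tr(\lambda_j)$ for all $j$ and all large $n$, and hence
$x_n=1$. So $\Lambda$ is discrete.

By (2), each element of $\Lambda$ is loxodromic or has trace $2$. Therefore
$\Lambda$ is torsion-free and embeds in $\PSL_2(\C)$. The quotient
$N=\Lambda\backslash\Hy$ is an orientable hyperbolic 3-manifold, and it is closed
because $H^3(N;\C)$ contains the non-zero class $F\xi$.

\smallskip
{\scshape The volumes agree.}
Give $N$ the orientation of $\Hy$. By Proposition \ref{volumes},
\[
\Vol N=\vol_{[N]}(FV)=\langle F\xi,[N]\rangle\Vol M
\]
is an integer multiple of $\Vol M$. Now that $N$ is known to be a closed
hyperbolic manifold, the proposition also applies to the normalised equivalence
$G$, which sends $E$ to $V$. So $\Vol M$ is an integer multiple of $\Vol N$, and
(3) follows. \hfill$\blacksquare$

\section{Spectra}

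Theorem \ref{main} gives the lengths of the closed geodesics of $N$, but not
their multiplicities. Menal-Ferrer and Porti \cite{mfp} observed that these can
be recovered from the Reidemeister torsions $\tau_M(V_k)$, and we follow their
method.

For $m\geq1$ the representation $V_{2m}$ is acyclic. M\"uller's formula
\cite{mueller}, in the form used in \cite{mfp}, states that for $m\geq3$
\begin{equation}\label{mueller}
\log\left|\frac{\tau_M(V_{2m})}{\tau_M(V_{2m-2})}\right|
=r_m(M)-\frac{2m}{\pi}\Vol M,
\qquad
r_m(M)=\sum_{[\gamma]\text{ primitive}}\log\bigl|1-\mu_\gamma^{-2m}\bigr| .
\end{equation}
The sum runs over the primitive conjugacy classes of $\Gamma$ and converges
absolutely. The opposite convention for torsion changes the sign of the left hand
side, which makes no difference below.

\begin{thm}\label{spectra}
The manifolds $M$ and $N$ have the same lengths of closed geodesics, counted with
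multiplicity, and the same spectrum of the Laplacian on functions.
\end{thm}

\begin{proof}
Let $C$ and $D$ be the cellular chain complexes of the universal covers of $M$
and $N$. They are finite resolutions of the trivial right modules by based free
modules over $\C\Gamma$ and $\C\Lambda$. The complex $D\otimes_{\C\Lambda}P$ is a
projective resolution of $\C\otimes_{\C\Lambda}P$. This right $\C\Gamma$-module
is trivial, as its dual is $\Hom_{\C\Lambda}(P,\one)=G\one$. So there is a
homotopy equivalence $D\otimes_{\C\Lambda}P\to C$.

Both manifolds have Euler characteristic zero. The bases therefore identify the
even and the odd part of the mapping cone with one and the same module
$(\C\Gamma)^a\oplus P^b$, and the sum of the differential and a contraction is an
automorphism $w$ of this module. After tensoring with $V_{2m}$, the determinant
of $w$ computes the torsion of the cone. By Theorem \ref{main} (1) and the
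multiplicativity of torsion, this is $\tau_M(V_{2m})/\tau_N(\Sym^{2m}E)$ up to
sign and inversion. By \eqref{det} there is thus a constant $t>0$ such that
\[
|\tau_M(V_{2m})|=t^{2m+1}\,|\tau_N(\Sym^{2m}E)|\qquad\text{for all }m\geq1 .
\]
As the volumes agree, \eqref{mueller} gives $r_m(M)-r_m(N)=2\log t$ for $m\geq3$.
The left hand side tends to zero, so in fact $r_m(M)=r_m(N)$.

For $\gamma\neq1$ let $n_\gamma$ be such that $\gamma$ is the $n_\gamma$-th power
of a primitive element. Consider the measure
\[
\sigma_M=\sum_{[\gamma]\neq1}\frac1{n_\gamma}
\Bigl(\delta_{\mu_\gamma^{-2}}+\delta_{\bar\mu_\gamma^{-2}}\Bigr)
\]
on the punctured unit disc. Its atoms accumulate only at $0$, and expanding the
logarithm gives $\int x^m\,d\sigma_M=-2r_m(M)$. So all the moments of order
$m\geq3$ of $\sigma_M-\sigma_N$ vanish. Suppose that this difference is non-zero,
and let $\rho$ be the largest modulus of one of its atoms. Divide the $m$-th
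moment by $\rho^m$. By dominated convergence the contribution of the atoms of
smaller modulus tends to zero. The remaining ones contribute a non-zero linear
combination of the $m$-th powers of finitely many numbers of modulus one, which
does not tend to zero. This contradiction shows that $\sigma_M=\sigma_N$.

The measure $\sigma_M$ determines, for each $\ell$, the sum of $1/n_\gamma$ over
the classes of length $\ell$. By induction on $\ell$ it determines the number of
primitive classes of each length, and hence the number of all of them.

Finally, in the Selberg trace formula for functions \cite[Chapter 5]{egm} the
identity contributes a multiple of the volume. A class $[\gamma]$ of length
$\ell$ contributes the value of the test function at $\ell$, with a weight
proportional to $\ell/(n_\gamma|\mu_\gamma-\mu_\gamma^{-1}|^2)$. So the geometric
side depends only on $\Vol M$ and $\sigma_M$, and the two spectra coincide.
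\end{proof}

\begin{cor}\label{finite}
Up to isomorphism there are only finitely many groups $\Lambda$ such that
$\C\Lambda$ and $\C\Gamma$ are Morita equivalent $\C$-algebras. If $M$ is
determined by its Laplace spectrum, or by its volume, among closed orientable
hyperbolic 3-manifolds, then every such $\Lambda$ is isomorphic to $\Gamma$.
\end{cor}

\begin{proof}
By Lemma \ref{normal} the equivalence may be taken to be normalised. By the
theorem of J{\o}rgensen and Thurston \cite[Chapter 6]{thurston}, only finitely
many hyperbolic 3-manifolds have a given volume. Both statements now follow from
Theorems \ref{main} and \ref{spectra}.
\end{proof}

The Weeks manifold is determined by its volume \cite{gmm}, and so are infinitely
many other closed orientable hyperbolic 3-manifolds \cite{hm}.

\section{Remarks}

\begin{rmk}
If $M$ is arithmetic then $N$ is commensurable with it. Indeed, $\Gamma$ is
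arithmetic if and only if its traces are algebraic integers, the field generated
by their squares has exactly one complex place, and these squares are bounded at
every real place \cite[Section 8.3]{mr}. By Theorem \ref{main} (2) these
conditions pass to $\Lambda$. Arithmetic hyperbolic 3-manifolds with the same
lengths of closed geodesics are commensurable \cite{reid,chlr}.
\end{rmk}

With integer coefficients one can sometimes say more. Let $B$ be a quaternion
division algebra over a number field with exactly one complex place, ramified at
all the real places, and let $\mathcal O$ be an order in $B$. The group
$\mathcal O^1$ of elements of reduced norm one is a cocompact lattice in
$\SL_2(\C)$. If $J\subset\mathcal O$ is an additive subgroup of finite index
which is closed under multiplication, then $\mathcal O^1\cap(1+J)$ is a subgroup
of finite index. The principal congruence subgroups are of this form.

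\begin{cor}\label{congruence}
Suppose that $\Gamma=\mathcal O^1\cap(1+J)$ is torsion-free. If $\Lambda$ is any
group with $\Z\Lambda\simeq\Z\Gamma$, then $\Lambda\simeq\Gamma$.
\end{cor}

\begin{proof}
After twisting by a character $\Lambda\to\{\pm1\}$, we may assume that the
isomorphism $\varphi\colon\Z\Lambda\to\Z\Gamma$ preserves augmentations. Then
restriction along $\varphi$ is a normalised equivalence. Take $V$ to be the
inclusion $\Gamma\subset\SL_2(\C)$, so that $E$ is the composition of $\varphi$
with the ring homomorphism $\Z\Gamma\to\mathcal O$. The latter maps the
augmentation ideal into $J$. Hence $E$ maps $\Lambda$ into $1+J$ and, being
unimodular, into $\Gamma$. By Theorem \ref{main} it is injective and its image
has the same covolume as $\Gamma$. So it is an isomorphism onto $\Gamma$.
\end{proof}

\begin{rmk}
The representations $V_k$ do not separate conjugacy classes with equal traces,
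and this is why our argument stops at the spectrum. To go further one would like
to control the representations $V_k\otimes W$, where $W$ has finite image. Their
volume is not maximal when $\dim W>1$, so Theorem \ref{rigidity} does not
identify their images under an equivalence.
\end{rmk}

\end{document}
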